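\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bj}{\mathbf{j}}
\allowdisplaybreaks

\begin{document}

\title[Fluctuations of primes in arithmetic progressions]{Large fluctuations of primes in arithmetic progressions to a single modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of primes up to $x$ in a reduced class modulo $q$ can exceed its mean, and can fall short of it, by any prescribed multiple of the conjectured standard deviation. This holds unconditionally for every modulus with $x^{1-1/C}\le q\le x/(\log x)^C$, where $C$ depends on the multiple. For $q=x^{1-\alpha}$ with $\alpha$ small and fixed, we obtain the multiple $(1-\varepsilon)\sqrt{\log(1/\alpha)}$.
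\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a large integer. This paper concerns the way in which the primes up to $x$ are shared among the reduced classes modulo $q$, when $x/q$ is at most a small power of $x$. We find classes whose share differs from the average by much more than the expected typical amount. There is no averaging over $q$ or $x$, and no condition on the factorization of $q$.

\subsection{Fluctuations of primes in progressions}

Put $\LL:=\log x$ and
\[
\vartheta(x):=\sum_{p\le x}\log p,\qquad
E(x;q,a):=\sum_{\substack{p\le x\\ p\equiv a\ (\mathrm{mod}\ q)}}\log p-\frac{\vartheta(x)}{\varphi(q)}.
\]
A conjecture of Hooley \cite{H} predicts that, in the ranges considered here, the root mean square of $E(x;q,a)$ over the reduced classes is asymptotic to
\[
\sigma:=\Big(\frac{x\log q}{\varphi(q)}\Big)^{1/2}.
\]
The distribution of $E(x;q,a)/\sigma$ is expected to be approximately normal once $x/q$ is large compared with $\log x$. If so, then both of the quantities
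\[
\Delta^{\pm}(x;q):=\max_{(a,q)=1}\ \frac{\pm E(x;q,a)}{\sigma}
\]
must tend to infinity. Our first theorem confirms this when $q=x^{1-o(1)}$ and $x/q$ grows faster than every power of $\log x$.

\begin{theorem}\label{thm1}
For every $A>0$ there is a constant $C$ such that $\Delta^{+}(x;q)>A$ and $\Delta^{-}(x;q)>A$ for all $x\ge C$ and all integers $q$ with
\[
x^{1-1/C}\le q\le \frac{x}{(\log x)^C}.
\]
\end{theorem}

The proof also gives a rate of growth.

\begin{theorem}\label{thm2}
Let $x$ be large and write $q=x^{1-\alpha}$.
\begin{enumerate}
\item[(i)] For each $\varepsilon>0$ there are $c,\alpha_0>0$ such that
\[
\Delta^{\pm}(x;q)\ge(1-\varepsilon)\sqrt{\log(1/\alpha)}\qquad\text{if}\quad \LL^{-c}\le\alpha\le\alpha_0.
\]
\item[(ii)] There are absolute constants $c_1,\alpha_1>0$ such that
\[
\Delta^{\pm}(x;q)\ge c_1\sqrt{\log(1/\alpha)}\qquad\text{if}\quad \LL^{-3/4}\le\alpha\le\alpha_1.
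\]
\end{enumerate}
\end{theorem}

For example, if $x/q=\exp((\log x)^\beta)$ with $1/4\le\beta<1$ fixed, then $E(x;q,a)$ takes values of each sign that are
\[
\gg_\beta\Big(\frac{x\log x\log\log x}{\varphi(q)}\Big)^{1/2}
\]
in size. Because both signs occur, the same lower bounds hold for the absolute value of the error if $\vartheta(x)/\varphi(q)$ is replaced by $x/\varphi(q)$, or by any other main term independent of $a$. We do not prove that $\Delta^\pm(x;q)\to\infty$ when $\alpha$ is fixed.

\subsection{Previous results and conjectures}

The normal law mentioned above was derived by Leung \cite{L}, in a suitable range, from a uniform version of the prime $k$-tuple conjecture. Lower bounds for the error term that do not depend on such a conjecture have come from three sources.

The first is the matrix method of Maier \cite{Mai}. It was adapted to progressions by Friedlander and Granville \cite{FG1,FG3}, and developed by Friedlander, Granville, Hildebrand and Maier \cite{FGHM} and by Granville and Soundararajan \cite[\S5]{GS}. For suitable $x$ it produces deviations far larger than ours when $x/q$ is small. However, these results do not reach beyond $x/q=\exp(\sqrt{\log x})$. Our theorems are of most interest on the other side of this threshold.

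The second is the variance. For an individual modulus, Friedlander and Goldston \cite{FGo} proved a lower bound of the conjectured order when $q\ge x/(\log x)^A$, and when $q\ge x^{2/3+\varepsilon}$ under the Generalized Riemann Hypothesis (GRH). See \cite{F} for an account of later work of Hooley, and Harper and Soundararajan \cite{HS} for averages over $q$. Such bounds give deviations of a bounded multiple of $\sigma$, of unspecified sign. In the companion problem of short intervals, Goldston and Y{\i}ld{\i}r{\i}m \cite{GY} obtained deviations of both signs on GRH by weighting the primes with the square of a short divisor sum. Their multiple of the standard deviation is also bounded.

The third is the explicit formula. Fiorilli and Martin \cite{FM} and de la Bret\`eche and Fiorilli \cite{BF} used it to exhibit unusually large fluctuations, for moduli that are extremely small in terms of $x$.

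To our knowledge, it was not previously known, even on GRH, that $\Delta^+(x;q)$ or $\Delta^-(x;q)$ is unbounded for $x/q=\exp((\log x)^\beta)$ with any fixed $1/2<\beta<1$.

\section{Inequalities, weights, and mean value estimates}

We average $E(x;q,a)$ over $a$ against a non-negative weight, chosen so that the average is large.

\subsection{Large sieve type inequalities}

Apart from the prime number theorem, we need only the following facts about primes. A star restricts a sum to primitive characters.

\begin{theorem}[Gallagher, Vaughan]\label{GV}
There is an absolute constant $0<b<1/10$ such that the following hold for large $X$.
\begin{enumerate}
\item[(i)] If $X^{1-2b}\le z\le X$, then
\[
\sum_{r\le X^{2b}}\ \sideset{}{^*}\sum_{\chi\ (\mathrm{mod}\ r)}\Big|\sum_{X<p\le X+z}\chi(p)\log p\Big|\ll z.
\]
\item[(ii)] If $U\ge1$, then
\[
\sum_{r\le U}\ \sideset{}{^*}\sum_{\chi\ (\mathrm{mod}\ r)}\max_{z\le X}\Big|\sum_{p\le z}\chi(p)\log p\Big|\ll\big(X+X^{5/6}U+X^{1/2}U^2\big)(\log XU)^4.
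\]
\end{enumerate}
\end{theorem}

Part (i) is a weak form of \cite[Theorem 7]{G1}: the terms subtracted there for the principal character and a possible exceptional character are $O(z)$. Part (ii) is Vaughan's mean value theorem \cite[Chapter 28]{D}, with the higher prime powers removed at a cost of $O(X^{1/2})$ for each character.

\subsection{Reduction of Theorems \ref{thm1} and \ref{thm2} to a single estimate}

Fix $0<\varepsilon<b/10$ and set
\[
B:=100/\varepsilon,\qquad h:=\lfloor x/q\rfloor-1.
\]

\begin{theorem}\label{thmK}
There is a constant $K_0(\varepsilon)$ with the following property. Suppose that $x\ge16$, $h\ge2$, and that $K\ge K_0(\varepsilon)$ is an integer satisfying
\begin{equation}\label{Kcond}
K^B\le\frac{\log h}{\log\LL}\qquad\text{and}\qquad K\le\frac{\varepsilon\LL}{10\log h}.
\end{equation}
Then, for each choice of sign, there are at least $q^{1-\varepsilon}$ reduced classes $a$ modulo $q$ such that
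\[
\pm E(x;q,a)\ge(1-10\varepsilon)\,\sigma\sqrt{\log K}.
\]
\end{theorem}

To obtain Theorem \ref{thm1}, fix $\varepsilon$ and then fix $K\ge K_0(\varepsilon)$ with $(1-10\varepsilon)\sqrt{\log K}>A$. In the stated range we have $(C-1)\log\LL\le\log h\le\LL/C$, so \eqref{Kcond} holds if $C$ is large.

In Theorem \ref{thm2} we have $\alpha\LL/2\le\log h\le\alpha\LL$. For (i), take $K=\lfloor\varepsilon/(10\alpha)\rfloor$ and $c=1/(B+2)$. Then \eqref{Kcond} holds, and $\log K\sim\log(1/\alpha)$ as $\alpha\to0$, so it only remains to rename $\varepsilon$. For (ii), fix $\varepsilon$ and take $K=\lfloor\alpha^{-1/(4B)}\rfloor$. Then $K^B\le\LL^{3/16}$ and $\log h\ge\LL^{1/4}/2$, so \eqref{Kcond} holds when $\alpha_1$ is small.

The rest of the paper proves Theorem \ref{thmK}. Implied constants may depend on $\varepsilon$, and $K_0(\varepsilon)$ is taken as large as necessary. By \eqref{Kcond}, this forces $h$ and $x$ to be large, while $h\le x^{\varepsilon/(10K)}$.

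\subsection{The weights}

Let
\[
Q:=x^{1/4-\varepsilon},\qquad Y:=Q^{1/K},\qquad W:=\prod_{\substack{p\le K^B\\ p\nmid q}}p,\qquad\kappa:=\frac{\varphi(W)}{W}.
\]
Since $W\le4^{K^B}$, the first condition in \eqref{Kcond} shows that, for any fixed $C$ and all sufficiently large $K$,
\begin{equation}\label{absorb}
\big(W\LL^{K^2}\big)^{C}\le h^{1/100}.
\end{equation}

Let $\mathcal D$ be the set of squarefree integers $d$ that are coprime to $qW$, satisfy $Y<d\le Q^{\varepsilon^3}$, and have a prime factor greater than $h^B$. Let $\mathcal T_m$ be the set of $m$-tuples of pairwise coprime elements of $\mathcal D$ with product at most $Q$. Thus $\mathcal T_0$ consists of the empty tuple, and $\mathcal T_m$ is empty for $m\ge K$.

Write $1_W(n)$ for the indicator function of $(n,W)=1$. For squarefree $d$ put
\[
\rho_d(n):=\prod_{p\mid d}\rho_p(n),\qquad
\rho_p(n):=\begin{cases}-1&\text{if }p\mid n,\\ 1/(p-1)&\text{if }p\nmid n.\end{cases}
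\]
We use $\EE$ for the mean value of a periodic function on the integers. Then
\begin{equation}\label{rho}
|\rho_p|\le1,\qquad\EE\rho_p=0,\qquad\EE|\rho_p|=\frac2p,\qquad\EE\rho_p^2=\frac1{p-1}.
\end{equation}

Let $\tau$ be a real number with $|\tau|\le\LL$. For $d\in\mathcal D$ set
\[
y(d):=\frac{\tau}{\sqrt h\,\log d},\qquad u(d):=\frac{\kappa h\,y(d)^2}{\varphi(d)},
\]
and note that $|y(d)|\le\LL/\sqrt h\le1$. Our weight is the square of
\begin{equation}\label{R}
R(a):=\sum_{m\ge0}\ \sum_{1\le j_1<\cdots<j_m\le h}\ \sum_{(d_1,\ldots,d_m)\in\mathcal T_m}\ \prod_{i=1}^m y(d_i)\,1_W(a+j_iq)\,\rho_{d_i}(a+j_iq).
\end{equation}
Its mean values are described by
\begin{align*}
N&:=\sum_{m\ge0}\frac1{m!}\sum_{(d_1,\ldots,d_m)\in\mathcal T_m}u(d_1)\cdots u(d_m),\\
M&:=\sum_{m\ge0}\frac1{m!}\sum_{(d_0,d_1,\ldots,d_m)\in\mathcal T_{m+1}}\frac{y(d_0)}{\varphi(d_0)}\,u(d_1)\cdots u(d_m).
\end{align*}
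We have $N\ge1$. Replacing $\tau$ by $-\tau$ preserves $N$ and changes the sign of $M$.

\begin{theorem}\label{means}
Let $\Theta:=\vartheta((h+1)q)-\vartheta(q)$. Uniformly for $|\tau|\le\LL$, we have
\begin{equation}\label{den}
\sum_{\substack{1\le a\le q\\(a,q)=1}}R(a)^2=\varphi(q)\big(N+O(h^{-9/10})\big)
\end{equation}
and
\begin{equation}\label{num}
\sum_{\substack{1\le a\le q\\(a,q)=1}}R(a)^2\sum_{\substack{q<p\le(h+1)q\\ p\equiv a\ (\mathrm{mod}\ q)}}\log p=(N+2M)\Theta+O(qh^{1/10}).
\end{equation}
\end{theorem}

\subsection{Reduction of Theorem \ref{thmK} to mean value estimates}

In \S\ref{sec4} we show that some $0<\tau\le\LL$ gives
\begin{equation}\label{ratio}
(1-7\varepsilon)\Big(\frac{\varphi(q)\LL\log K}{4qh}\Big)^{1/2}\le\frac MN\le1,
\end{equation}
and that $R(a)^2\le x^{\varepsilon/2}$ for $1\le a\le q$ whenever $|\tau|\le\LL$. Use this value of $\tau$ or its negative, according to the sign required. In what follows $a$ runs over $1\le a\le q$ with $(a,q)=1$.

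The inner sum in \eqref{num} omits at most two primes up to $x$ from the class $a$, and $\Theta=\vartheta(x)+O(q\LL)$. Hence Theorem \ref{means} gives
\[
\frac{\sum_aR(a)^2E(x;q,a)}{\sum_aR(a)^2}=\frac{2M}{N}\cdot\frac{\Theta}{\varphi(q)}+O\big(h^{1/10}\LL^2\big).
\]
We have $\Theta\ge(1-\varepsilon)x$ by the prime number theorem. Also $qh\le x$ and $\sigma\ge\sqrt h$. By \eqref{ratio} and \eqref{absorb}, it follows that
\[
\pm\sum_aR(a)^2E(x;q,a)\ge(1-9\varepsilon)\,\sigma\sqrt{\log K}\sum_aR(a)^2.
\]
Let $\mathcal A$ be the set of $a$ with $\pm E(x;q,a)\ge(1-10\varepsilon)\sigma\sqrt{\log K}$. Using the trivial bound $E(x;q,a)\ll h\LL$, we obtain
\[
\varphi(q)\ll\varepsilon\sigma\sqrt{\log K}\sum_aR(a)^2\le\sum_{a\in\mathcal A}R(a)^2|E(x;q,a)|\ll|\mathcal A|\,x^{\varepsilon/2}h\LL.
\]
Thus $|\mathcal A|\ge q^{1-\varepsilon}$, as Theorem \ref{thmK} asserts.

\subsection{Remarks}

We comment on the origin of the weight and on the main difficulty.

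\begin{enumerate}
\item[(I)] The function $\rho_d$ is a normalized Ramanujan sum, and $R^2$ is a multidimensional Selberg weight of the kind introduced by Maynard \cite{May} and Tao (see also \cite{P}). The choice $y(d)\propto1/\log d$, the second moment argument in Lemma \ref{opt}, and the resulting factor $\log K$ all have counterparts in that work. Similar coefficients occur in Soundararajan's resonance method \cite{S}. Here the dimension $h$ may be a power of $x$, but each term of \eqref{R} involves fewer than $K$ of the numbers $a+jq$.

\medskip

\item[(II)] The relative gain $2M/N$ is only about $h^{-1/2}$, so the mean values are needed with a power saving in $h$. The saving of a power of $\log x$ in the Bombieri--Vinogradov theorem is not enough. We obtain the saving from the weight instead, by averaging over the positions $j_i$, in the spirit of Gallagher's average of the singular series \cite{G2}.

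\medskip

\item[(III)] As $a$ varies, the numbers $a+jq$ run through a different interval for each $j$, and we cannot compare the primes in two such intervals to the required accuracy. For this reason we never use cancellation in the position of the prime: Lemma \ref{main} holds for each position separately. Upper bounds for character sums then suffice, and exceptional zeros cause no trouble.
\end{enumerate}

\section{A twisted mean value result}

Let $P$ be the product of the primes $p\le Q$ that do not divide $q$. Then $R$ has period $P$. For a character $\chi$ modulo $P$ and $1\le j\le h$, define
\[
c_j(\chi):=\frac{P}{\varphi(P)}\,\EE\Big(R(a)^2\,\overline\chi(a+jq)\Big),
\]
the mean being taken over $a$.

\begin{lemma}\label{main}
The following hold uniformly for $|\tau|\le\LL$ and $1\le j\le h$.
\begin{enumerate}
\item[(i)] We have $\EE R^2=N+O(h^{-9/10})$.
\item[(ii)] If $\chi$ is principal, then $c_j(\chi)=N+2M+O(h^{-9/10})$.
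\item[(iii)] If $\chi$ has conductor $r>1$, then
\[
c_j(\chi)\ll\min\big(h^{-9/10},\ h^{1/100}r^{-1+4/B}\big),
\]
and $c_j(\chi)=0$ when $r>WQ^2$.
\end{enumerate}
\end{lemma}

The proof occupies \S\ref{sec5}. First we deduce Theorem \ref{means}.

If $|F|\le1$ and $F$ has a period $k$ coprime to $q$, then
\[
\sum_{\substack{1\le a\le q\\(a,q)=1}}F(a)=\sum_{e\mid q}\mu(e)\sum_{1\le n\le q/e}F(en)=\varphi(q)\,\EE F+O\big(2^{\omega(q)}k\big).
\]
Every prime dividing an element of $\mathcal D$ exceeds $K^B$. Hence, for given $m$, a number $D$ is the product of at most $K^{\omega(D)}\le D^{1/B}$ tuples in $\mathcal T_m$. So \eqref{R} has at most $(h+1)^KQ^{1+1/B}$ terms, and the expansion of $R^2$ has at most $x^{\varepsilon/3}Q^2$ terms. Each of these is bounded by $1$ and has a period at most $WQ^2$ that is coprime to $q$. The left-hand side of \eqref{den} is therefore
\[
\varphi(q)\,\EE R^2+O\big(2^{\omega(q)}x^{\varepsilon/3}WQ^4\big)=\varphi(q)\,\EE R^2+O(x^{1-3\varepsilon}).
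\]
As $\varphi(q)/h\gg x^{1-\varepsilon}$, part (i) of the lemma gives \eqref{den}.

For $(n,P)=1$, orthogonality of characters gives
\[
R(n-jq)^2=\sum_{\chi\ (\mathrm{mod}\ P)}c_j(\chi)\chi(n).
\]
A prime $p>q$ is coprime to $qP$, since $q>Q$. Thus the left-hand side of \eqref{num} equals
\[
\sum_{j=1}^h\ \sum_{\chi\ (\mathrm{mod}\ P)}c_j(\chi)\,\vartheta_j(\chi),\qquad\vartheta_j(\chi):=\sum_{jq<p\le(j+1)q}\chi(p)\log p,
\]
and in $\vartheta_j(\chi)$ we may replace $\chi$ by the primitive character inducing it. The principal character contributes $(N+2M)\Theta+O(qh^{1/10})$.

Now fix $j$. Since $j\le h\le x^b\le(jq)^{2b}$, Theorem \ref{GV}(i) applies with $X=jq$ and $z=q$. Together with the first bound in Lemma \ref{main}(iii), it shows that the conductors $1<r\le x^b$ contribute $O(qh^{-9/10})$. For $x^b<r\le WQ^2$ we use the second bound in Lemma \ref{main}(iii), and Theorem \ref{GV}(ii) on dyadic ranges. As $WQ^2\le x^{1/2}$, these conductors contribute
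\[
\ll h^{1/100}x^{2/B}\LL^5\big(x^{1-b}+x^{5/6}+Wx^{1-2\varepsilon}\big)\ll x^{1-\varepsilon}\ll\frac qh.
\]
Summing over $j$ gives \eqref{num}.

\section{Two auxiliary lemmas}\label{sec4}

\begin{lemma}\label{opt}
There is a value $0<\tau\le\LL$ for which \eqref{ratio} holds.
\end{lemma}

\begin{proof}
Put
\[
\delta:=\frac{\varphi(qW)}{qW}=\kappa\,\frac{\varphi(q)}q,\qquad S_k:=\sum_{d\in\mathcal D}\frac1{\varphi(d)(\log d)^k},\qquad G(z):=\sum_{\substack{d\le z\\(d,qW)=1}}\frac{\mu^2(d)}{\varphi(d)}.
\]
For $z\ge\LL$ we have
\begin{equation}\label{G}
\delta\log z\le G(z)\le\prod_{\substack{p\le z\\ p\nmid qW}}\Big(1+\frac1{p-1}\Big)\ll\delta\log z.
\end{equation}
The first inequality holds because $G(z)/\delta\ge\sum_{d\le z}\mu^2(d)/\varphi(d)\ge\log z$. The last follows from Mertens' theorem, since $qW\le x$ has at most $\LL$ prime factors greater than $\LL$.

By \eqref{G}, the squarefree $d>Y$ that are coprime to $qW$ and have no prime factor greater than $h^B$ satisfy
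\[
\sum_d\frac1{\varphi(d)\log d}\ll\frac{\delta\log h^B}{\log Y}\ll\delta,
\]
where we used \eqref{Kcond}. Partial summation and \eqref{G} now give
\begin{equation}\label{S1}
S_1=\int_Y^{Q^{\varepsilon^3}}\frac{G(z)}{z(\log z)^2}\,\mathrm dz+O(\delta)\ge\delta\log(\varepsilon^3K)-O(\delta)\ge(1-\varepsilon)\,\delta\log K.
\end{equation}
Define $\tau>0$ by
\[
\kappa\tau^2S_1=(1-\varepsilon)\log Q.
\]
Since $\kappa\ge\delta\gg1/\log\LL$, we have $\tau\le\LL$. Deleting $d_0$ from a tuple in $\mathcal T_{m+1}$ leaves a tuple in $\mathcal T_m$, so $M/N\le\tau S_1/\sqrt h\le1$.

For the lower bound, note that $\sum_{d\in\mathcal D}u(d)\log d=(1-\varepsilon)\log Q$. Hence $\lambda:=\sum_{d\in\mathcal D}u(d)$ is at most $K$. Take independent random variables $m,d_0,d_1,d_2,\ldots$ as follows. The variable $m$ is Poisson with mean $\lambda$. The variable $d_0$ takes the value $d\in\mathcal D$ with probability $1/(S_1\varphi(d)\log d)$, and each $d_i$ with $i\ge1$ takes it with probability $u(d)/\lambda$. Then
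\begin{equation}\label{prob}
N\le e^\lambda,\qquad M=e^\lambda\,\frac{\tau S_1}{\sqrt h}\ \mathbb P\big((d_0,\ldots,d_m)\in\mathcal T_{m+1}\big).
\end{equation}
The sum $\log d_1+\cdots+\log d_m$ has mean $(1-\varepsilon)\log Q$ and variance
\[
\sum_{d\in\mathcal D}u(d)(\log d)^2\le\varepsilon^3(\log Q)^2.
\]
As $d_0\le Q^{\varepsilon^3}$, Chebyshev's inequality shows that $d_0\cdots d_m>Q$ with probability at most $\varepsilon^3/(\varepsilon-\varepsilon^3)^2\le2\varepsilon$.

Next, for $k=1,2$ we have $S_k\ge\delta(\log Q)^{1-k}$ by \eqref{S1}. So for any prime $p$,
\[
\frac1{S_k}\sum_{\substack{d\in\mathcal D\\ p\mid d}}\frac1{\varphi(d)(\log d)^k}\le\frac{G(Q)}{(p-1)S_k(\log Y)^k}\ll\frac{K^2}p.
\]
The expected number of pairs among $d_0,\ldots,d_m$ is $\lambda+\lambda^2/2\ll K^2$. Hence the probability that some pair has a common factor is $\ll K^6\sum_{p>K^B}p^{-2}$, which is less than $\varepsilon$.

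The probability in \eqref{prob} is therefore at least $1-3\varepsilon$, and
\[
\frac MN\ge(1-3\varepsilon)\Big(\frac{(1-\varepsilon)S_1\log Q}{\kappa h}\Big)^{1/2}.
\]
Inserting \eqref{S1} and $\log Q=(1-4\varepsilon)\LL/4$ completes the proof.
\end{proof}

\begin{lemma}\label{sup}
If $|\tau|\le\LL$ and $1\le a\le q$, then $R(a)^2\le x^{\varepsilon/2}$.
\end{lemma}

\begin{proof}
There are at most $(h+1)^K\le x^{\varepsilon/8}$ choices of $m$ and $j_1,\ldots,j_m$ in \eqref{R}. Fix one, and let $n=\prod_i(a+j_iq)\le x^K$. Inserting the factor $(Q/(d_1\cdots d_m))^{4/B}\ge1$, we bound the absolute value of the sum over $\mathcal T_m$ by
\[
Q^{4/B}\prod_{p\mid n}\Big(1+\frac K{p^{4/B}}\Big)\prod_{p\le Q}\Big(1+\frac K{p-1}\Big).
\]
Now $n$ has $O(K\LL)$ prime factors, and $K\le\LL^{1/B}$. So the logarithm of the first product is $\ll K(K\LL)^{1-4/B}\le\LL^{1-2/B}$. The second product is $\LL^{O(K)}$. The whole expression is thus at most $x^{\varepsilon/8}$, and the lemma follows.
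\end{proof}

\section{Proof of Lemma \ref{main}}\label{sec5}

We treat the three parts together, writing $j_0$ in place of $j$. Let $g$ be either the constant function $1$, in which case we put $r=1$, or the function $(P/\varphi(P))\overline\chi$, where $\chi$ has conductor $r$. We must estimate
\[
I:=\EE\big(R(a)^2g(a+j_0q)\big).
\]
In both cases $g=\prod_{p\mid P}g_p$, where $g_p$ has period $p$, $|g_p|\le2$ and $\EE|g_p|=1$. If $p\mid r$ then $\EE g_p=0$. If $p\nmid r$ then $g_p$ is constant on the non-zero classes modulo $p$. Put $s:=r/(r,W)$.

\subsection{Reduction to local factors}

Multiply together two terms of \eqref{R}, and list in any order the positions $j_1,\ldots,j_n$, other than $j_0$, that occur in at least one of them. For $0\le i\le n$, let $d_i$ and $d_i'$ be the moduli attached to $j_i$ in the first and second terms, with the value $1$ if the position is absent. This gives
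\begin{equation}\label{expand}
I=\sum_{n=0}^{2K}\frac1{n!}\sum_{\bd,\bd'}y(\bd,\bd')\sum_{\substack{1\le j_1,\ldots,j_n\le h\\ j_0,j_1,\ldots,j_n\text{ distinct}}}T(\bj),\qquad T(\bj):=\EE\prod_{i=0}^nf_i(a+j_iq).
\end{equation}
Here the entries of $\bd=(d_0,\ldots,d_n)$ that exceed $1$ form a tuple in some $\mathcal T_m$, the same is true of $\bd'$, and $d_id_i'>1$ for $i\ge1$. We have written
\[
y(\bd,\bd'):=\prod_{i=0}^ny(d_i)y(d_i'),\qquad f_i:=1_W\,\rho_{d_i}\rho_{d_i'}\quad(i\ge1),
\]
with $y(1):=1$. Finally, $f_0:=g$ if $d_0=d_0'=1$, and $f_0:=g\,1_W\rho_{d_0}\rho_{d_0'}$ otherwise.

Call an index $i\ge1$ \emph{single} if one of $d_i,d_i'$ equals $1$. Let $v$ be the number of single indices, and let $v_0\in\{0,1,2\}$ count how many of $d_0,d_0'$ exceed $1$. Then
\begin{equation}\label{ybound}
|y(\bd,\bd')|\le\LL^{2K}h^{-n+v/2-v_0/2}.
\end{equation}

Let $D\le Q^2$ be the least common multiple of all the $d_i$ and $d_i'$. By the Chinese remainder theorem, $T(\bj)=\prod_{p\mid P}T_p(\bj)$, where $T_p$ is the mean of the product of the factors of period $p$. If $p\mid W$ then $|T_p|\le1$. If $p\nmid WD$ then $T_p=\EE g_p$, so $T$ vanishes unless $s\mid D$. This proves that $c_{j_0}(\chi)=0$ for $r>WQ^2$.

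A prime $p\mid D$ divides at most one entry of $\bd$ and at most one entry of $\bd'$. So $T_p$ is the mean of $g_p(a+j_0q)$ times one or two translates of $\rho_p$. By \eqref{rho}, for arbitrary integers $j_1,\ldots,j_n$,
\begin{equation}\label{Tbound}
|T_p(\bj)|\le\frac4p\quad(p\mid D),\qquad|T(\bj)|\le\frac{4^{\omega(D)}}D.
\end{equation}

Given $n$ and $D$, there are at most $(n+2)^{2\omega(D)}\le(16K^2)^{\omega(D)}$ pairs $\bd,\bd'$. Every prime $p\mid s$ satisfies $320K^2\le K^3\le p^{3/B}$. Hence
\begin{equation}\label{count}
\sum_{n=0}^{2K}\frac1{n!}\sum_{\substack{\bd,\bd'\\ s\mid D}}\frac{20^{\omega(D)}}D\ll s^{-1+3/B}\prod_{p\le Q}\Big(1+\frac{320K^2}p\Big)\le s^{-1+3/B}\LL^{O(K^2)}.
\end{equation}

\subsection{Single indices and large conductors}

Suppose that $j_0,\ldots,j_n$ are distinct elements of $[1,h]$. For each single index $i$, take the largest prime factor of $d_id_i'$, and let $\mathcal P$ be the set of primes obtained. They all exceed $h^B$. Each arises from at most two indices, so $|\mathcal P|\ge v/2$.

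Let $p\in\mathcal P$ arise from the index $i$, and suppose that $p\nmid r$. Then
\[
T_p(\bj)=\EE\big(\rho_p(a+j_iq)H(a)\big),
\]
where $H(a)$ is either $g_p(a+j_0q)$ or $g_p(a+j_0q)\rho_p(a+j_{i'}q)$ with $i'\ne i$. The function $H$ is bounded by $2$, and is equal to a constant outside at most two classes modulo $p$. Since $p>h$ and $p\nmid q$, neither of these is the class $-j_iq$. So $\rho_p(a+j_iq)=1/(p-1)$ on them. Because $\EE\rho_p=0$, we may subtract the constant from $H$, and we find that
\[
|T_p(\bj)|\le\frac8{p(p-1)}\le\frac4p\cdot\frac4p.
\]
Combining this with \eqref{Tbound}, we obtain
\begin{equation}\label{single}
h^{v/2}|T(\bj)|\le\frac{4^{\omega(D)}}D\prod_{\substack{p\in\mathcal P\\ p\mid r}}h\prod_{\substack{p\in\mathcal P\\ p\nmid r}}\frac{4h}p\le\frac{4^{\omega(D)}}D\prod_{\substack{p\in\mathcal P\\ p\mid r}}p^{1/B}\prod_{\substack{p\in\mathcal P\\ p\nmid r}}\frac1h.
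\end{equation}

The right-hand side is always at most $r^{1/B}4^{\omega(D)}/D$. There are at most $h^n$ choices of $\bj$, and $s\ge r/W$. So \eqref{ybound}, \eqref{count} and \eqref{absorb} give
\[
I\ll r^{1/B}s^{-1+3/B}\LL^{O(K^2)}\ll h^{1/100}r^{-1+4/B}.
\]
This is the second bound in (iii). When $r>h$ it also implies the first.

From now on assume that $r\le h$. Then no prime in $\mathcal P$ divides $r$. By \eqref{single}, the same calculation shows that the terms of \eqref{expand} with $v\ge1$ contribute $O(h^{-99/100})$. The terms with $v=0$ and $v_0=2$ also contribute $O(h^{-99/100})$, because of the factor $h^{-v_0/2}$ in \eqref{ybound}.

\subsection{Averaging over the positions}

It remains to treat the terms with $v=0$ and $v_0\le1$. For these, $|y(\bd,\bd')|\le\LL^{2K}h^{-n}$. We claim that
\begin{equation}\label{average}
\sum_{\substack{1\le j_1,\ldots,j_n\le h\\ j_0,j_1,\ldots,j_n\text{ distinct}}}T(\bj)=h^n\prod_{i=0}^n\EE f_i+O\Big(K^2h^{n-1}Ws\,\frac{20^{\omega(D)}}D\Big)
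\end{equation}
when $s\mid D$. When $s\nmid D$, both the sum and the main term vanish.

Dropping the distinctness condition adds $O(K^2h^{n-1})$ tuples, which is acceptable by \eqref{Tbound}. Now fix $i\ge1$ and regard $T$ as a function of $j_i$, the other positions being arbitrary fixed integers. Let $p\mid D/s$. If $p\nmid d_id_i'$, then $T_p$ does not depend on $j_i$. Otherwise
\[
T_p=\EE\big(\rho_p(a+j_iq)^eH(a)\big)=\beta_1+\beta_2H(-j_iq),
\]
where $e\in\{1,2\}$, and $H,\beta_1,\beta_2$ do not depend on $j_i$. As before, $H$ is constant outside at most two classes modulo $p$. In view of \eqref{Tbound}, $T_p$ is then a linear combination of the constant $1$ and the indicators of at most two classes of $j_i$ modulo $p$, with coefficients whose absolute values sum to at most $20/p$.

The product of the $T_p$ with $p\mid Ws$ has period $Ws$ in $j_i$, and is bounded by $4^{\omega(s)}/s$. Multiplying out, we express $T$ as a linear combination of indicators of residue classes of $j_i$, with coefficients whose absolute values sum to at most $Ws\,20^{\omega(D)}/D$. A class to any modulus $k$ contains $h/k+O(1)$ integers in $[1,h]$. Therefore
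\[
\sum_{1\le j_i\le h}T(\bj)=\frac hP\sum_{j_i\ (\mathrm{mod}\ P)}T(\bj)+O\Big(Ws\,\frac{20^{\omega(D)}}D\Big).
\]
Apply this for $i=1,\ldots,n$ in turn. Since $(q,P)=1$, as $a,j_1,\ldots,j_n$ run independently through the classes modulo $P$, so do $a+j_0q,\ldots,a+j_nq$. The complete average of $T$ is thus $\prod_i\EE f_i$, and \eqref{average} follows.

By \eqref{count} and \eqref{absorb}, and because $s\le h$, the error terms in \eqref{average} contribute
\[
\ll h^{-1}Ws^{3/B}\LL^{O(K^2)}\ll h^{-9/10}
\]
to $I$.

\subsection{Deduction of Lemma \ref{main}}

For $i\ge1$, \eqref{rho} shows that $\EE f_i=0$ unless $d_i=d_i'$. In that case
\[
h\,y(d_i)^2\,\EE f_i=\frac{\kappa h\,y(d_i)^2}{\varphi(d_i)}=u(d_i).
\]
So the main terms with $v_0=0$ add up to $N\,\EE g$. In the terms with $v_0=1$ we may suppose that $d_0'=1$, provided we include a factor $2$. Altogether, for $r\le h$,
\[
I=N\,\EE g+2\sum_{n\ge0}\frac1{n!}\sum_{(d_0,\ldots,d_n)\in\mathcal T_{n+1}}y(d_0)\,\EE\big(g\,1_W\rho_{d_0}\big)\,u(d_1)\cdots u(d_n)+O(h^{-9/10}).
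\]

If $g=1$, then $\EE(1_W\rho_{d_0})=0$, which gives (i). Otherwise $g$ is supported on integers coprime to $P$, where $1_W\rho_{d_0}$ takes the constant value $1/\varphi(d_0)$. Hence
\[
I=(N+2M)\,\EE g+O(h^{-9/10}).
\]
Since $\EE g$ equals $1$ for the principal character and $0$ for every other character, this proves (ii) and the remaining case of (iii). \qed

\end{document}
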